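\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}

\begin{document}

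\title{Eisenstein extensions and non-critical $L$-values for ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study extension classes in the mixed Hodge structure on the relative cohomology of a pair of ball quotients.
An Eisenstein series on $\U(n,1)$ cuts out an extension of a Hecke character by the motive of a stable cusp form on $\U(n-1,1)$.
We show that it does not split and, for regular weights, that its period is a non-critical value of the standard $L$-function up to an algebraic number.
This proves a weak form of Beilinson's conjecture, formulated with mixed motives, for all $n$ and all twists of weight $\leq -3$ for which rank one is predicted.
Deligne's conjecture for the critical twists is obtained along the way.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $X$ be a noncompact locally symmetric variety.
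Its cohomology carries a mixed Hodge structure, in which all weight graded quotients but the lowest come from the cusps.
Ma \cite{Ma} computed the edge components of these quotients by the corank spectral sequence.
For Hilbert modular varieties he recovered in this way a theorem that Harder had proved with Eisenstein series,
and he suggested that the two theories have a deeper connection.

The graded quotients do not record how the weights are glued together, and it is in the gluing that one expects arithmetic.
According to Harder's program \cite{Hd}, Eisenstein classes should produce the extensions of motives
which, by Beilinson's conjecture \cite{Be}, account for non-critical $L$-values.
The purpose of this paper is to construct such extensions from ball quotients of arbitrary dimension and to compute their periods.

Let us introduce some notation.
We fix an imaginary quadratic field $K\subset\C$.
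A \textit{motive} is a mixed Nori motive over $K$ with coefficients in $\Qb\subset \C$ (\cite{HM}).
Let $W$ be a hermitian space over $K$ of signature $(n-1,1)$ with $n\geq 2$.
Let $\sigma$ be a cuspidal automorphic representation of $\U(W)$,
cohomological for the representation $V_\lambda$ of highest weight $\lambda_1\geq\cdots\geq\lambda_n$,
whose base change $\Pi$ to $\GL_n(\A_K)$ is cuspidal.
Every cohomological conjugate self-dual cuspidal $\Pi$ arises in this way if $4\nmid n$,
or if $\Pi$ is square-integrable at a non-split finite place.
We call $\lambda$ \textit{regular} if $\lambda_1>\cdots>\lambda_n$.

The $\sigma_f$-part of the middle cohomology of the Shimura variety of $\U(W)$ is a pure motive $M$ of rank $n$, with Hodge types
\begin{equation*}
(h_j,h_j')=(\lambda_j+n-j,\; j-1-\lambda_j), \qquad 1\leq j\leq n.
\end{equation*}
Let $\psi$ be a Hecke character of $K$ with $\psi_\infty(z)=z^{-a}\bar z^{-b}$, $a,b\in\Z$, and let $M(\psi)$ be its motive.
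We put
\begin{equation*}
N=M\otimes M(\psi)^\vee, \qquad L(N,s)=L\big(s+\tfrac{1-n}{2},\,\Pi\otimes\psi^{-1}\big),
\end{equation*}
without Gamma factors.
We always work with this automorphic $L$-function; for its comparison with the \'etale realization, which is not used, see \cite{Mo}.
The motive $N$ has weight $w=n-1-a-b$ and Hodge types $(p_j,q_j)=(h_j-a,\,h_j'-b)$.

For any motive $\E$, consider the map
\begin{equation}\label{eqn: period map}
\E_{\C}\longrightarrow \E_{\C}/F^0\oplus \E_{\C}/\Fb^0 .
\end{equation}
The source has a Betti $\Qb$-structure and the target has a de Rham $\Qb$-structure.
If \eqref{eqn: period map} is bijective, $\E$ is called \textit{critical}, and the determinant $c^+(\E)\in\C^\times/\Qb^\times$ is its period
in the sense of Deligne \cite{De2} and Scholl \cite{Sch}.
For $N$ with $w<0$ the map is injective. Its cokernel is the Deligne cohomology $H^1_{\D}(N)$, of dimension
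\begin{equation*}
r(N)=\#\{\, j \mid p_j<0,\ q_j<0\,\}.
\end{equation*}
Let $w\leq -3$, so that the Euler product for $L(N,0)$ converges.
Then $r(N)$ is the order of vanishing of $L(N^\vee(1),s)$ at $s=0$.
Beilinson's conjecture predicts a critical extension of $\Qb(0)^{r(N)}$ by $N$ with period $L(N,0)$ (\cite{Sch}, \cite{Ne}).
We write $x\sim y$ for $x\in \Qb^\times y$.
Our main result is the following.

\begin{theorem}\label{thm: main}
Assume that $w\leq -3$ and $r(N)=1$.
Then there exists an extension of motives over $K$
\begin{equation*}
0\to N\to \E\to \Qb(0)\to 0
\end{equation*}
whose regulator spans $H^1_{\D}(N)$. In particular $\E$ is critical and non-split.
If $\lambda$ is regular, then
\begin{equation*}
L(N,0)\sim c^+(\E).
\end{equation*}
\end{theorem}

There is no restriction on $n$, on the ramification, or on which Hodge component of $N$ is the non-critical one.
The proof also treats the case $r(N)=0$.
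We call $\psi$ \textit{exceptional} if $w=-2$ and $\psi\psi^c=|\cdot|^{-n-1}$.

\begin{theorem}\label{thm: Deligne}
Assume that $\lambda$ is regular, $w\leq -2$, $\psi$ is not exceptional and $r(N)=0$.
Then $L(N,0)\sim c^+(N)$.
\end{theorem}

Since $c^+(\E)$ is a determinant of periods of $\E$ and their conjugates, we obtain the following.

\begin{corollary}
If $\lambda$ is regular, $w\leq -3$ and $r(N)\leq 1$, then $L(N,0)$ lies in the ring of Kontsevich--Zagier periods with $\pi$ inverted.
\end{corollary}

Theorem \ref{thm: main} is a weak form of Beilinson's conjecture in the following respects.
The identity holds up to $\Qb^\times$.
We do not show that $\E$ comes from a higher Chow cycle.
We neither bound the Ext group from above nor examine the integrality conditions at the bad places.

Results of this kind in the literature known to us concern motives of small rank:
Hecke characters \cite{Den}, modular curves and their products \cite{Be}, Picard modular surfaces \cite{PS}, \cite{Shi},
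and Siegel varieties of small degree \cite{Le}, \cite{CLR}; see also \cite{ABH}.
They have the merit of producing classes in motivic cohomology. Most of them start from modular units or the Eisenstein symbol.

Theorem \ref{thm: Deligne} has close predecessors.
Harris \cite{Ha2} expressed critical values by Petersson norms on unitary groups of various signatures,
and in \cite{Ha3} he compared these with the periods of $M$ up to archimedean constants.
Grobner, Harris and Lin \cite{GHL} treat Rankin--Selberg products over CM fields,
for much more regular weights and under an archimedean hypothesis, which was recently addressed by Januszewski \cite{Ja}.
Our proof is independent of these works, and we need it as a step toward Theorem \ref{thm: main}.

Let us outline the proof.
The Shimura variety $Y$ of $\U(W)$ is a divisor in a ball quotient $X$ of dimension $n$.
An Eisenstein series gives a morphism $M(\psi)\to H^n(X)$, with suitable coefficients, which vanishes on $Y$.
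The sequence
\begin{equation*}
H^{n-1}(Y)\to H^n(X,Y)\to H^n(X)\to H^n(Y)
\end{equation*}
then yields $\E$.
This use of relative cohomology is not ours.
It is the method by which Sangiovanni Vincentelli and Skinner \cite{SS} construct Euler systems, following ideas of Harder and Sharifi
(see the accounts in \cite{HKM}, \cite{Sha}), and its adaptation to other pairs of groups belongs to their program.
Our contribution is the computation of the extension class and of its period.

The Eisenstein class has two explicit representatives, one adapted to $F$ and one to $\Fb$.
Their difference has an explicit primitive, and the regulator is the integral of this primitive against a cusp form on $Y$.
This is a zeta integral of the type of \cite{GPR}, \cite{JZ}.
It equals $L(N,0)$ times an unknown number, built from CM values of a cusp form that is in general not holomorphic.
The key point is that the same number appears when $\psi$ is moved into either of the two adjacent critical ranges.
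There the integral is a cup product in coherent cohomology.
Comparing the three cases, we eliminate the unknown by induction on $n$.

The paper is organized as follows.
\S\ref{sec: MHS} and \S\ref{sec: ball} contain preliminaries on periods and on ball quotients.
In \S\ref{sec: Eis} we construct the Eisenstein classes, and in \S\ref{sec: restriction} we restrict them to $Y$.
The theorems are proved in \S\ref{sec: proof}, and \S\ref{sec: example} gives examples.
Appendix \ref{sec: appendix} evaluates the archimedean integral used in \S\ref{sec: restriction}.

\section{Mixed Hodge theory}\label{sec: MHS}

In this section we express $c^+(N)$ and $c^+(\E)$ by simpler invariants.
We use that motives have a weight filtration and that pure motives are semisimple (\cite{HM} Chapter 10).

\subsection{Rational structures}

For a motive $\E$, the space $\E_\C=\E_B\otimes_{\Qb}\C$ has three $\Qb$-structures $\E_B$, $\E_{dR}$, $\E_{dR}'$.
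For the cohomology of a pair of varieties, the second is algebraic de Rham cohomology over $\Qb$.
The third is its complex conjugate, that is, the de Rham realization at the other embedding of $K$.
The filtration $F$ is defined on $\E_{dR}$ and $\Fb$ is defined on $\E_{dR}'$.
These are the structures used in \eqref{eqn: period map}.

Let $E_0$ be an elliptic curve over $\Qb\cap\R$ with complex multiplication by $K$, and let $\Omega$ be a real period of $E_0$.
We say that a motive is \textit{of CM type} if over $\Qb$ it lies in the tannakian category generated by $H^1(E_0)$.
We put
\begin{equation*}
\gamma(p,q)=\Omega^{p-q}\pi^{q}.
\end{equation*}
If $C$ is of CM type, of rank one and of Hodge type $(p,q)$, then Legendre's relation gives
\begin{equation}\label{eqn: CM period}
C_{dR}=\gamma(p,q)\,C_B, \qquad C_{dR}'=\gamma(q,p)\,C_B .
\end{equation}
This applies to $M(\psi)$, which has type $(a,b)$ (\cite{Sp}).
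We write $\gamma=\gamma(a,b)$ and $\gamma'=\gamma(b,a)$.

\begin{lemma}\label{lem: CM}
Let $C$ be a motive of CM type. If the Galois group of $K$ acts on an \'etale realization of $C$ by the character attached to $\psi$,
then $C$ is a direct sum of copies of $M(\psi)$.
\end{lemma}

\begin{proof}
The motivic Galois group over $\Qb$ acts on $C\otimes M(\psi)^\vee$ through the torus ${\rm Res}_{K/\Q}\mathbb{G}_m$.
Every small open subgroup of the Galois group has Zariski dense image in this torus.
So $C\otimes M(\psi)^\vee$ is an Artin motive, and its Galois action is trivial.
\end{proof}

\subsection{Periods and regulators}\label{ssec: periods}

Let $\omega_j\in M^{h_j,h_j'}$ correspond to a generator of $\Gr_F^{h_j}M_{dR}$,
and let $\omega_j'\in M^{h_j,h_j'}$ correspond to a generator of $\Gr_{\Fb}^{h_j'}M_{dR}'$.
We define $Q_j,\delta\in\C^\times/\Qb^\times$ by
\begin{equation*}
\omega_j=Q_j\,\omega_j', \qquad \omega_1\wedge\cdots\wedge\omega_n\in \delta\cdot\det M_B .
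\end{equation*}
We identify $N_\C$ with $M_\C$ by a generator of $M(\psi)_B$.

Let $\E$ be an extension of $\Qb(0)$ by $N$, and let $\varepsilon'\in F^0\E_\C$ and $\varepsilon''\in\Fb^0\E_\C$ be lifts of $1$.
The \textit{regulator} of $\E$ is
\begin{equation*}
\reg(\E)=\varepsilon'-\varepsilon''\;\in\; N_\C/(F^0+\Fb^0)=H^1_{\D}(N).
\end{equation*}

\begin{lemma}\label{lem: c+}
Let $w<0$.

(1) If $p_1,\dots,p_j\geq 0$ and $q_{j+1},\dots,q_n\geq 0$, then
$c^+(N)\sim \delta^{-1}\gamma^{n-j}\gamma'^{\,j}\,Q_1\cdots Q_j$.

(2) Suppose that $r(N)=1$ with $p_i,q_i<0$, and that $\reg(\E)=Z\,\omega_i'$ with $Z\neq0$.
Then $\E$ is critical and $c^+(\E)\sim Z\,\delta^{-1}\gamma^{n-i+1}\gamma'^{\,i}\,Q_1\cdots Q_{i-1}$.
\end{lemma}

\begin{proof}
Up to a unipotent change of basis, the vectors $\omega_l/\gamma$ with $p_l<0$ form a de Rham basis of $N_\C/F^0$.
Likewise the $\omega_l'/\gamma'$ with $q_l<0$ form one of $N_\C/\Fb^0$.
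This gives (1).
In (2), the line $\det\E_B$ is spanned by $\delta^{-1}\omega_1\wedge\cdots\wedge\omega_n\wedge\varepsilon'$,
and \eqref{eqn: period map} sends $\varepsilon'$ to $(0,\varepsilon'-\varepsilon'')$.
The resulting matrix is triangular after reordering, and the formula follows.
\end{proof}

\section{Ball quotients}\label{sec: ball}

In this section we recall what we need about the cohomology of ball quotients, and we choose auxiliary data independent of $\psi$.

\subsection{The Hodge filtration}\label{ssec: Hodge}

Let $H=\U(W)$ and $W_\C=W\otimes_K\C$, so that $H_\C=\GL(W_\C)$.
Let $\D_W$ be the ball of negative lines in $W_\C$.
At a point of $\D_W$ we give the negative line the Hodge type $(1,-1)$, and its orthogonal complement the type $(0,0)$.
This makes $V_\lambda$ a variation of Hodge structure of weight $0$.
Let $Y$ be the Shimura variety of $H$ at a sufficiently small level, with its canonical model over $K$,
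and let $\overline Y$ be its toroidal compactification.

The product of $Y$ with a finite $K$-scheme parametrizes pairs of a CM elliptic curve $A_0$ and an abelian variety $A$ with $K$-action.
The local system $W$ is $\Hom_K(H_1(A_0),H_1(A))$ (\cite{RSZ}).
Thus $V_\lambda$ is cut out from a Kuga family by Young symmetrizers.
Its cohomology groups, absolute or relative to a subvariety, are motives, and Hecke operators act on the absolute ones.

Let $o\in\D_W$ be spanned by a vector of $W$, and let $H_o<H(\R)$ be its stabilizer.
We identify a $V_\lambda$-valued differential form on $Y$ with the function on $H(\Q)\backslash H(\A)$
whose value at $h$ is the pullback of the form by $h$, evaluated at $o$.
This function $\Phi$ takes values in $\bigwedge^\bullet T_o^*\D_W\otimes V_\lambda$ and satisfies $\Phi(hk)=k^{-1}\Phi(h)$ for $k\in H_o$.
The space of values has a $\Qb$-structure coming from $W$.

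We use the following facts (\cite{Fa}, \cite{Ha1}, \cite{HZ}; see also \cite{Su}).

\smallskip
(H1) The cohomology $H^*(Y,V_\lambda)$ is computed by the smooth forms that are slowly increasing together with all their derivatives.
Give an $(r,r')$-form with values in the Hodge component $(m,-m)$ the \textit{type} $(r+m,r'-m)$.
The two filtrations by type compute $F$ and $\Fb$, and $d$ is strict for both.
This is compatible with embeddings of ball quotients, so the mapping cone computes relative cohomology with its filtrations.

\smallskip
(H2) The complex $\Gr_F$ is the Dolbeault resolution of a complex of vector bundles on $\overline Y$, associated with a complex of $H_o$-modules.
By Kostant's theorem, its cohomology in degree $n-j$ is an irreducible summand $\B_j$ of $F$-degree $h_j$, which occurs only once.
Hence $\Gr_F^pH^*(Y,V_\lambda)=0$ unless $p$ is some $h_j$, and
\begin{equation*}
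\Gr_F^{h_j}H^{n-1}(Y,V_\lambda)=H^{j-1}(\overline Y,\B_j)
\end{equation*}
compatibly with the de Rham structure.

\smallskip
The bundles associated with $H_o$-modules are tensor constructions in the two Hodge bundles of $W$.
By the Kodaira--Spencer isomorphism they include the logarithmic cotangent bundle.
Therefore a map of $H_o$-modules defined over $\Qb$ induces a map of bundles defined over $\Qb$.

\subsection{The motive $M$}\label{ssec: motive}

We use two consequences of the endoscopic classification for unitary groups
(\cite{Mok}, \cite{KMSW}, \cite{AGIKMS}; the weighted fundamental lemma on which it rests is proved in \cite{HD}).
A \textit{segment} is a sum $\rho|\cdot|^{(d-1)/2}\boxplus\cdots\boxplus\rho|\cdot|^{(1-d)/2}$
with $\rho$ unitary, cuspidal and conjugate self-dual.

\smallskip
(A1) A discrete automorphic representation of a unitary group for $K/\Q$ has a base change, which is an isobaric sum of segments.
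It is compatible with local base change at almost all places and at the split places, and with infinitesimal characters.

\smallskip
(A2) Let $\Pi$ be cohomological, conjugate self-dual and cuspidal. For any unitary group of the same rank,
the discrete spectrum with base change $\Pi$ is cuspidal. It consists of all products of members of the local $L$-packets, each with multiplicity one.
The local packets are non-empty at the quasi-split places, and the packet at infinity is a discrete series packet.

\smallskip
By \cite{JS}, the Hecke eigenvalues of $\Pi$ do not occur in the boundary cohomology of $Y$.
Hence their generalized eigenspace in $H^{n-1}(Y,V_\lambda)$ is a direct summand consisting of cuspidal classes.
By (A2), the multiplicity space $M$ of $\sigma_f$ has rank $n$ and the Hodge types $(h_j,h_j')$.

A nonzero $\Qb$-rational vector $\varphi\in\sigma_f$ defines an embedding $M\hookrightarrow H^{n-1}(Y,V_\lambda)$.
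We put $\langle z,z'\rangle=\int_Y z\wedge\overline{z'}$ when $z'$ is cuspidal, using the flat hermitian form on $V_\lambda$.
The orthogonal projection $H^{n-1}(Y,V_\lambda)\to M$ is given by a Hecke operator with coefficients in $\Qb$, so it is a morphism of motives.

\begin{lemma}\label{lem: delta}
We have $\langle\omega_j',\omega_j\rangle\sim\pi^{n-1}$ and $\delta^2\sim\pi^{n(n-1)}Q_1\cdots Q_n$.
\end{lemma}

\begin{proof}
The class $\overline{\omega_j'}$ is de Rham rational in a graded piece of the compactly supported cohomology of $V_\lambda^\vee$.
So the first assertion is Poincar\'e duality in de Rham cohomology.
The form $\langle\,,\rangle$ is nondegenerate and $\Qb$-valued on $M_B$, and the $\omega_j$ are orthogonal.
Hence $|\delta|^2\sim\pi^{n(n-1)}\prod Q_j$, and it remains to show that $\bar\delta\sim\delta$.

Conjugation of the coordinates in an orthogonal basis of $W$ defines an automorphism $c$ of $H$.
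It also defines an antiholomorphic involution $c$ of $Y$ and of its Kuga families.
In modular terms this conjugates an abelian variety together with its $K$-action, so it comes from an isomorphism over $\Qb$ with the conjugate variety.
Thus $z\mapsto\overline{c^*z}$ is an antilinear automorphism of $H^{n-1}(Y,V_\lambda)_\C$ which preserves the Betti and the de Rham structures.
It carries the $\sigma_f$-part to the $(\bar\sigma_f\circ c)$-part, and $\bar\sigma_f\circ c\simeq\sigma_f$ by \cite{MVW} Chapter 4, II.1.
So $M_\C$ has an antilinear automorphism preserving $M_B$ and $M_{dR}$. Its determinant shows that $\bar\delta\sim\delta$.
\end{proof}

\subsection{CM values}\label{ssec: CM values}

We choose a negative vector $e_-\in W$ and put $U=e_-^\perp$, $S=\U(U)$ and $o=\C e_-$.
If $n$ is odd, we choose $e_-$ so that $S$ is not quasi-split at some inert prime.
This is possible because $W$ then represents all negative rational numbers.
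We rescale the hermitian form so that $(e_-,e_-)=-1$.

Fix an index $1\leq i\leq n$.
Let $e_j$ $(1\leq j\leq n,\ j\neq i)$ be an orthonormal basis of $U\otimes_K\Qb$, and let $dz_j$ be the corresponding cotangent vectors at $o$.
We put
\begin{equation*}
\alpha=\bigwedge_{j<i}d\bar z_j\wedge\bigwedge_{j>i}dz_j .
\end{equation*}
Let $v_\lambda\in V_\lambda$ be a rational highest weight vector for the ordered basis $e_1,\dots,e_{i-1},e_-,e_{i+1},\dots,e_n$.
Then $\alpha\otimes v_\lambda$ is the highest weight vector of an irreducible $H_o$-module $T$.
Its weight is $\lambda_i+n+1-2i$ on $e_-$, and $\mu_j$ on $e_j$, where
\begin{equation*}
\mu_j=\lambda_j+1\quad(j<i),\qquad \mu_j=\lambda_j-1\quad (j>i).
\end{equation*}
The image of $\omega_i$ under the embedding given by $\varphi\in\sigma_f$ is represented by a harmonic cusp form $\omega_\varphi$.
By the description of the cohomology of discrete series (\cite{BW} II.5), $\omega_\varphi$ takes values in $T$.

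Let $\mathcal T$ be the space of smooth functions $\varphi'\colon S(\A_f)\to T$ with $\varphi'(gu)=g\varphi'(u)$ for $g\in S(\Q)$.
It is a semisimple representation of $S(\A_f)$ defined over $\Qb$. We put
\begin{equation*}
\PP(\varphi',\varphi)=\int_{S(\Q)\backslash S(\A_f)}\langle\varphi'(u),\omega_\varphi(u)\rangle\,du .
\end{equation*}
This is an $S(\A_f)$-invariant sesquilinear form, given by a finite sum of CM values.
Here and below, inner products on modules such as $T$ are invariant and defined over $\Qb$.
Compact open subgroups have rational volume, and the measure on $H(\R)$ induces a volume form on $\D_W$ that is algebraic at $o$.

The next lemma uses a standard globalization argument (cf.~\cite{Pr}).

\begin{lemma}\label{lem: tau}
There is an irreducible $\tau_f\subset\mathcal T$ with $\PP\neq0$ on $\tau_f\times\sigma_f$, whose base change $\Pi'$ is cuspidal.
If $n\geq3$, then $\Pi'$ is also the base change of a cuspidal representation of weight $(\mu_j)_{j\neq i}$ of a unitary group of signature $(n-2,1)$.
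\end{lemma}

\begin{proof}
Let $p$ be a split prime.
Since $\sigma_p$ is generic, its restriction to $S(\Q_p)=\GL_{n-1}(\Q_p)$ contains the Gelfand--Graev representation (\cite{BZ}).
So there is a vector $\varphi\neq0$ in the supercuspidal part of $\sigma_f|_{S(\Q_p)}$.
By weak approximation, $H(\Q)H(\A_f^p)$ is dense in $H(\A)$.
After translating $\varphi$ by $H(\A_f^p)$, we may therefore assume that $\omega_\varphi(1)\neq0$.
Then $\omega_\varphi|_{S(\A_f)}$ is a nonzero element of $\mathcal T$ which is supercuspidal at $p$.
We take a constituent $\tau_f$ not orthogonal to it. By (A1), $\Pi'$ is cuspidal.

For the second assertion we apply (A2).
If $n-1$ is odd, all unitary groups of this rank are quasi-split at all finite places.
If $n-1$ is even, let $q$ be an inert prime where $S$ is not quasi-split.
There is a hermitian space of signature $(n-2,1)$ which is split at $q$ and isomorphic to $U$ at all other finite places.
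In both cases all local packets are non-empty.
\end{proof}

We fix $\tau_f$ and rational pure tensors $\varphi'\in\tau_f$, $\varphi\in\sigma_f$ with $\PP_i:=\PP(\varphi',\varphi)\neq0$.
We write $\omega=\omega_\varphi$.
These data depend on $i$ but not on $\psi$.

Let $N'$ be formed from $(\Pi',\psi)$ as $N$ is from $(\Pi,\psi)$. For $n=2$ it is the motive of the character $\Pi'\psi^{-1}$.
It has weight $w-1$ and Hodge types
\begin{equation}\label{eqn: types N'}
(p_j,\,q_j-1)\quad (j<i),\qquad (p_j-1,\,q_j)\quad (j>i).
\end{equation}

\section{Eisenstein classes}\label{sec: Eis}

Let $V=W\oplus Ke_+$ with $(e_+,e_+)=1$, and let $G=\U(V)$.
We denote by $\D_V$ its ball, by $G_o$ the stabilizer of $o$, and by $X$ its Shimura variety, which has dimension $n$.
The levels are taken small enough, and such that $Y\to X$ is a closed immersion (\cite{De1} 1.15).
In this section we construct a morphism from $M(\psi)$ to the middle cohomology of $X$.

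\begin{definition}\label{def: admissible}
The character $\psi$ is \textit{admissible for $i$} if $w\leq-2$, $\psi$ is not exceptional,
$p_j\geq0$ for $j<i$, $q_j\geq0$ for $j>i$, and one of the following holds:
\begin{equation*}
({\rm N})\ \ p_i<0,\ q_i<0,\ w\leq-3;\qquad ({\rm C}')\ \ p_i=0;\qquad ({\rm C}'')\ \ q_i=0 .
\end{equation*}
\end{definition}

Case (N) is the situation of Theorem \ref{thm: main}. In the other two cases $N$ is critical.
In all cases $N'$ is critical by \eqref{eqn: types N'}.
Let $\psi$ be admissible, and put
\begin{equation*}
A=\lambda_i-1-p_i=a-n-1+i,\qquad B=\lambda_i+1+q_i=i-b,
\end{equation*}
and $\nu=A-B=-w-2$. Then
\begin{equation*}
\Lambda=(\lambda_1,\dots,\lambda_{i-1},A,B,\lambda_{i+1},\dots,\lambda_n)
\end{equation*}
is dominant. Let $V_\Lambda$ be the corresponding representation of $G$.

\subsection{Siegel domain realization}\label{ssec: forms}

The vectors $\ell=e_++e_-$ and $\ell'=(e_+-e_-)/2$ are isotropic, with $(\ell,\ell')=1$.
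Let $P<G$ be the stabilizer of $K\ell$, and let $P_u$ be its unipotent radical.
A Levi subgroup is generated by $S$ and the elements $m(t)$, $t\in K^\times$, which fix $U$ and send $\ell'\mapsto t\ell'$, $\ell\mapsto\bar t^{-1}\ell$.
Note that $P\cap H=S$.

A point of $\D_V$ is spanned by a unique vector
\begin{equation*}
\mathbf x=\ell'+\sum_{j\neq 0,i}z_je_j-z_0\ell,\qquad y:=z_0+\bar z_0-\sum_{j\neq 0,i}|z_j|^2>0 .
\end{equation*}
At $o$ we have $\mathbf x=-e_-$ and $y=1$.
We now read $\alpha$ as a form on $\D_V$ in these coordinates.
Define $\mathsf g\colon\D_V\to\GL(V_\C)$ by
\begin{equation*}
\mathsf g e_j=e_j-\bar z_j\ell,\qquad \mathsf g(-e_-)=\mathbf x,\qquad \mathsf g e_+=\mathbf x+y\ell .
\end{equation*}
This is an orthogonal frame, and $\mathsf g(o)=1$.

Let $\mathbf Q<\GL(V_\C)$ be the block upper triangular group for the ordered decomposition
$e_1,\dots,e_{i-1},\langle e_+,e_-\rangle,e_{i+1},\dots,e_n$.
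The subspace of $V_\Lambda$ fixed by its unipotent radical is $\Sym^\nu\langle e_+,e_-\rangle\otimes\det^B$, with weight $\lambda_j$ on $e_j$.
It has the basis $v_l=(-e_-)^le_+^{\nu-l}$, $0\leq l\leq\nu$.
We define $V_\Lambda$-valued forms
\begin{gather*}
\theta'=y^{-B}\,\partial y\wedge\alpha\otimes\mathsf gv_\nu,\qquad
\theta''=-y^{-B}\,\bar\partial y\wedge\alpha\otimes\mathsf gv_0,\\
\eta_l=\frac{y^{1-B}}{\nu+1}\,\alpha\otimes\mathsf gv_l,\qquad \eta=\sum_{l=0}^\nu\eta_l .
\end{gather*}

\begin{lemma}\label{lem: forms}
(1) The types of $\theta'$, $\theta''$, $\eta_l$ are $(a,n-a)$, $(n-b,b)$, $(n-b+l,\,b-1-l)$ respectively.

(2) These forms are $P_u(\R)$-invariant, and pullback by $m(t)$ multiplies them by $t^{-a}\bar t^{-b}$.

(3) We have $d\theta'=d\theta''=0$ and $d\eta=\theta'-\theta''$.
\end{lemma}

\begin{proof}
The vector $\mathsf gv_l$ has Hodge type $(B+l,-B-l)$, which gives (1).
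The frame $\mathsf g$ is $P_u(\R)$-equivariant, and $y$, $\alpha$ are $P_u(\R)$-invariant.
The element $m(t)$ divides $z_j$ by $t$ and $y$ by $t\bar t$.
Its pullback fixes $\mathsf ge_j$ and divides $\mathsf ge_\pm$ by $t$.
The total factor is $(t\bar t)^{B-1}\,\bar t^{1-i}\,t^{i-n}\,t^{-A-B}=t^{-a}\bar t^{-b}$, which proves (2).

For (3), let $\mathsf g_0$ be the transformation fixing $\ell$ and the $e_j$ with $j>i$, and given by
\begin{equation*}
\mathsf g_0e_j=e_j-\bar z_j\ell\quad(j<i),\qquad \mathsf g_0\ell'=\ell'+\sum_{j>i}z_je_j .
\end{equation*}
It involves only the variables whose differentials occur in $\alpha$, so $d\mathsf g_0\wedge\alpha=0$. Put
\begin{equation*}
\zeta=z_0-\sum_{0<j<i}|z_j|^2,\qquad \zeta'=\zeta-y=-\bar z_0+\sum_{j>i}|z_j|^2 .
\end{equation*}
Then $\mathsf g_0^{-1}\mathsf g\in\mathbf Q$.
Its Levi component fixes the $e_j$ and sends $-e_-\mapsto\ell'-\zeta\ell$, $e_+\mapsto\ell'-\zeta'\ell$, so it has determinant $y$.
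Hence
\begin{equation*}
y^{-B}\mathsf gv_l=\mathsf g_0\big((\ell'-\zeta\ell)^l(\ell'-\zeta'\ell)^{\nu-l}\big).
\end{equation*}
Moreover $d\zeta\wedge\alpha=\partial y\wedge\alpha$ and $d\zeta'\wedge\alpha=-\bar\partial y\wedge\alpha$.
Writing $v(t)=(\ell'-t\ell)^\nu$, we obtain
\begin{equation*}
\theta'=d\zeta\wedge\alpha\otimes\mathsf g_0v(\zeta),\quad
\theta''=d\zeta'\wedge\alpha\otimes\mathsf g_0v(\zeta'),\quad
\eta=\alpha\otimes\mathsf g_0\int_{\zeta'}^{\zeta}v(t)\,dt .
\end{equation*}
Now (3) follows by differentiation.
\end{proof}

Let $\theta$ be one of $\theta',\theta'',\eta_l$.
Its value at $o$ is a highest weight vector for $G_o$, for the order $e_1,\dots,e_{i-1},e_+,e_{i+1},\dots,e_n$, and has weight $\mu_j$ on $e_j$.
By (2), the $S(\R)$-translates of $\theta$ are determined by their values at $o$.
So they span a copy of $T$.
We write $v\mapsto\theta_v$ for the equivariant map from $T$ which sends $\alpha\otimes v_\lambda$ to $\theta$.
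Lemma \ref{lem: forms} holds for every $v\in T$.

\subsection{Eisenstein series}\label{ssec: Eis}

Let $I_s(\psi,\tau)$ be the space of smooth functions $f\colon G(\A_f)\to\tau_f$ with
\begin{equation*}
f(\mathsf n\,m(t)\,u\,g)=\psi(t)|t|^{-s}\,\tau(u)f(g),\qquad \mathsf n\in P_u(\A_f),\ u\in S(\A_f).
\end{equation*}
Put $\chi=(\psi^c)^{-1}|\cdot|^{-n/2}$, so that $|\chi|=|\cdot|^{(\nu+1)/2}$.
Then $I_0(\psi,\tau)$ is the normalized induction of $\chi\otimes\tau_f$, with $\chi$ evaluated on the scalar acting on $\ell$.
Its system $\mathfrak m$ of unramified Hecke eigenvalues has base change $\chi\boxplus\Pi'\boxplus(\chi^c)^{-1}$.

Let $\partial X$ be the Borel--Serre boundary.
By Kostant's theorem, the limit of $H^n(\partial X,V_\Lambda)$ over all levels is a direct sum of representations $I_0(\psi_1,\tau_1)$.
Here $\tau_1$ is automorphic on $S$, and the weight of $\psi_1$ is one of the numbers
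\begin{equation}\label{eqn: Kostant}
n+1+\Lambda_j-\Lambda_{j+1}\;>\;n .
\end{equation}

\begin{lemma}\label{lem: isolate}
The system $\mathfrak m$ does not occur in the discrete spectrum of $G$.
If it occurs in a summand $I_0(\psi_1,\tau_1)$ of $H^n(\partial X,V_\Lambda)$, then $\psi_1=\psi$.
\end{lemma}

\begin{proof}
We claim that $\chi$ lies in no segment contained in $\chi\boxplus\Pi'\boxplus(\chi^c)^{-1}$.
As $\Pi'$ is unitary and cuspidal, such a segment has length $\nu+2\leq3$.
Length $2$ means that $\psi$ is exceptional.
Length $3$ means that $n=2$ and $\Pi'\psi^{-1}=|\cdot|^2$, which contradicts the criticality of $N'$.
This proves the claim.

The first assertion now follows from (A1) and \cite{JS}.
In the second, $\chi$ cannot occur in the base change of $\tau_1$, so it equals $\chi_1$ or $(\chi_1^c)^{-1}$.
The latter has negative exponent by \eqref{eqn: Kostant}.
\end{proof}

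We choose $f_s=\otimes_p f_{s,p}\in I_s(\psi,\tau)$ as follows.
Let $\Sigma\ni2$ be a finite set of primes outside which $K$, $U$, $\psi$, $\varphi$, $\varphi'$ are unramified.
For $p\notin\Sigma$, let $f_{s,p}$ be spherical with $f_{s,p}(1)=\varphi_p'$.
For $p\in\Sigma$, take a compact open subgroup $J_p<H(\Q_p)$ which fixes $\varphi$, and such that $J_p\cap S(\Q_p)$ fixes $\varphi'$.
Since $S\backslash H$ is open in $P\backslash G$, the set $P(\Q_p)J_p$ is open and closed.
Let $f_{s,p}$ be supported on this set and equal to $\varphi'_p$ on $J_p$.

Evaluating at $1\in S(\A_f)$, we regard $f_s(g_f)$ as a vector in $T$. It is algebraic for $s=0$.
By Lemma \ref{lem: forms} (2), the form $y^s\theta_{f_s(g_f)}$ on $\D_V\times G(\A_f)$ is $P(\Q)$-invariant.
So we can define
\begin{equation*}
\Eis(\theta,s)=\sum_{g\in P(\Q)\backslash G(\Q)}g^*\big(y^s\theta_{f_s}\big).
\end{equation*}
This converges for ${\rm Re}(s)\gg0$ and continues meromorphically (\cite{MW}).
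Since $\chi$ has positive exponent, the leading coefficient of a pole at $s=0$ would be square-integrable.
By Lemma \ref{lem: isolate}, no section of this induced representation gives a pole there.

We write $\Eis(\theta)=\Eis(\theta,0)$.
These forms are slowly increasing and have the types of Lemma \ref{lem: forms} (1).
Differentiating $y^s$ only adds $s$ times a series which is holomorphic at $0$.
Therefore $\Eis(\theta')$ and $\Eis(\theta'')$ are closed, and
\begin{equation}\label{eqn: transgression}
d\Eis(\eta)=\Eis(\theta')-\Eis(\theta'').
\end{equation}

\begin{proposition}\label{prop: motivic}
There is a morphism of motives $M(\psi)\to H^n(X,V_\Lambda)$ which sends a generator of $M(\psi)_B$ to $[\Eis(\theta')]=[\Eis(\theta'')]$.
Its composite with the restriction to $H^n(Y,V_\Lambda)$ is zero.
\end{proposition}

\begin{proof}
Let $C\subset H^n(X,V_\Lambda)$ be the generalized eigenspace of $\mathfrak m$. It is a submotive, and $C_\C$ contains our class.
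Interior classes are represented by square-integrable harmonic forms.
So by Lemma \ref{lem: isolate}, $C$ injects into the sum of the summands $I_0(\psi,\tau_1)$ of $H^n(\partial X,V_\Lambda)$.

We first identify $C$.
By Pink's theorem (\cite{Pi} 5.3.1), the Galois group acts on $H^n(\partial X,V_\Lambda)$ through the reciprocity map of the boundary Shimura datum.
The line $F^1V_\C=\C\mathbf x$ maps isomorphically to $V_\C/\ell^\perp$, so this map is $t\mapsto m(t)^{\pm1}$.
Hence the Galois group acts on $C$ by the character attached to $\psi^{\pm1}$.
The sign is $+$, since $C$ has positive weights.
Thus $C$ is pure of weight $a+b>n$.

Apply the weight spectral sequence to a toroidal compactification of the Kuga family.
It shows that $C$ is a subquotient of a Tate twist of the cohomology of the boundary strata.
Over $\Qb$ these are toric bundles over abelian varieties isogenous to powers of $E_0$.
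So $C$ is of CM type, and it is a sum of copies of $M(\psi)$ by Lemma \ref{lem: CM}.

Next we show that $[\Eis(\theta')]$ is Betti rational. This can be checked on $\partial X$.
There the class is given by the constant term, which is the sum of $\theta'_{f_0}$ and a second closed $P_u$-invariant form.
On the second, $m(t)$ with $t>0$ acts by $t^{-(2n-a-b)}$.
Since $2n-a-b<n$, its class in $H^n({\rm Lie}\,P_u,V_\Lambda)$ vanishes by \eqref{eqn: Kostant}.
The first term is a Lie algebra cocycle defined over $\Qb$, and the van Est isomorphism for the unipotent group $P_u$ is rational.
This proves the first assertion.

An isotropic line in $W$ is orthogonal to $e_+$, while no line in the $H(\Q_p)$-orbit of $\ell$ is.
So $f_0$ vanishes at the cusps of $Y$, by our choice at $p\in\Sigma$.
Hence the restriction of our class to $Y$ comes from $H^n_c(Y,V_\Lambda)$, which has weights $\leq n$.
As $M(\psi)$ has weight $>n$, the restriction is zero.
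\end{proof}

\section{Restriction to the divisor}\label{sec: restriction}

This is the central part of the paper.
We compute one integral, and then interpret it in each of the three cases of Definition \ref{def: admissible}.

\subsection{The zeta integral}

We put
\begin{equation*}
\theta=\eta_{-1-q_i},\quad \theta',\quad \theta''\qquad\text{in the cases }({\rm N}),\ ({\rm C}'),\ ({\rm C}'')\text{ respectively}.
\end{equation*}
In each case $\xi=\theta(o)$ has weight $\lambda_i+n+1-2i$ on $e_-$, and weight $\mu_i:=A+B-\lambda_i$ on $e_+$.
Let $\widetilde T$ be the irreducible $G_o$-module generated by $\xi$. Its highest weight on $o^\perp$ is $(\mu_1,\dots,\mu_n)$.
We identify $T$ with the $H_o$-submodule generated by $\xi$, so that $\xi=\alpha\otimes v_\lambda$.
As a function on $G(\A)$, the form $\Eis(\theta)$ takes values in $\widetilde T$.

\begin{proposition}\label{prop: zeta}
Put $Z(\psi)=\pi^w\,\PP_i\,L(N,0)/L(N',0)$. Then $Z(\psi)\in\C^\times$ and
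\begin{equation*}
\int_{H(\Q)\backslash H(\A)}\langle\Eis(\theta)(h),\omega(h)\rangle\,dh\;\sim\;\pi^{n-1}Z(\psi).
\end{equation*}
\end{proposition}

\begin{proof}
Let $I(s)$ be the same integral for $\Eis(\theta,s)$. It is meromorphic, since $\omega$ is rapidly decreasing.
We compute it for ${\rm Re}(s)\gg0$ in two steps, and then specialize.

\smallskip
\textit{Step 1: unfolding.}
The set $P(\Q)\backslash G(\Q)$ parametrizes the isotropic lines in $V$.
Those in $W$ do not contribute, by the support of $f_s$.
Each of the others has a unique generator $e_++x$ with $x\in W$ and $(x,x)=-1$.
By Witt's theorem they form one $H(\Q)$-orbit, with stabilizer $S(\Q)$.
Let $\Phi_s(g)v\in\widetilde T$ be the function on $G(\R)$ attached to $y^s\theta_v$. Then
\begin{equation*}
I(s)=\int_{S(\Q)\backslash H(\A_f)}\int_{H(\R)}\langle\Phi_s(h_\infty)f_s(h_f),\,\omega(h_fh_\infty)\rangle\,dh_\infty\,dh_f .
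\end{equation*}
By Proposition \ref{prop: arch}, the inner integral is $I_\infty(s)\langle f_s(h_f),\omega(h_f)\rangle$,
where $I_\infty(s)$ is a rational function with $I_\infty(0)\sim\pi^{n-1}$.
Hence
\begin{equation*}
I(s)=I_\infty(s)\int_{S(\A_f)\backslash H(\A_f)}\PP(f_s(h),h\varphi)\,dh .
\end{equation*}

\smallskip
\textit{Step 2: the finite places.}
We integrate over one prime at a time.
A prime $p\in\Sigma$ contributes a positive rational volume.
For $p\notin\Sigma$ the result is known (cf.~\cite{JZ}). To fix the normalizations, we recall how it follows from the doubling method.

Let the superscript $-$ denote a change of sign of the form.
Identifying $Ke_+\oplus U^-$ with $W^-$, we have $V\oplus U^-=W\oplus W^-$.
The diagonal of $W$ is spanned by $\ell$ and the diagonal of $U$.
Let $F_s$ be the normalized spherical section on $\U(W\oplus W^-)(\Q_p)$, induced from the character $\chi|\cdot|^s\circ\det$ of the stabilizer of the diagonal.
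Let $\epsilon$ be the quadratic character of $K$, and put
\begin{equation*}
d_n(s)=\prod_{j=1}^nL_p(2s+j,\,\chi|_{\Q}\,\epsilon^{n-j}).
\end{equation*}
For an unramified representation $\rho$ of $H(\Q_p)$, the operator $\int F_s(h)\rho(h)\,dh$ acts on the spherical vector by
$L_p(s+\frac12,\rho\times\chi)/d_n(s)$ (\cite{Li}, \cite{LR}).

Consider the function
\begin{equation*}
\tilde f(g)=\int_{S(\Q_p)}F_s(ug)\,\tau(u)^{-1}\varphi'\,du,\qquad g\in G(\Q_p).
\end{equation*}
It is spherical and has the same $P(\Q_p)$-equivariance as $f_{s,p}$.
The restriction of $F_s$ to $\U(U\oplus U^-)$ is the spherical section with parameter $s+\frac12$.
So $\tilde f$ is $f_{s,p}$ multiplied by $L_p(s+1,\tau^\vee\times\chi)/d_{n-1}(s+\frac12)$.
On the other hand, the invariance of $\PP$ gives
\begin{align*}
\int_{S(\Q_p)\backslash H(\Q_p)}\PP(\tilde f(h),h\varphi)\,dh
&=\int_{H(\Q_p)}F_s(h)\,\PP(\varphi',h\varphi)\,dh\\
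&=\frac{L_p(s+\frac12,\sigma^\vee\times\chi)}{d_n(s)}\,\PP(\varphi',\varphi).
\end{align*}
By conjugate self-duality, $L_p(s+\frac12,\sigma^\vee\times\chi)=L_p(N,s)$ and $L_p(s+1,\tau^\vee\times\chi)=L_p(N',s)$.
Write $\chi|_\Q\,\epsilon^{n-1}=\chi_0|\cdot|^{-w-1}$, where $\chi_0$ has finite order.
Up to a nonzero rational factor we obtain
\begin{equation*}
I(s)=I_\infty(s)\,\PP_i\,\frac{L^\Sigma(N,s)}{L^\Sigma(N',s)\,L^\Sigma(2s-w,\chi_0)} .
\end{equation*}

\smallskip
\textit{Step 3: the value at $s=0$.}
We have $\chi_0(-1)=(-1)^{a+b+n-1}=(-1)^w$, so $L^\Sigma(-w,\chi_0)\sim\pi^{-w}$.
In the unitary normalization, $L(N,0)$ and $L(N',0)$ are values at $-w/2\geq1$ and $(1-w)/2>1$.
So they are finite and nonzero, and the same holds for each Euler factor (\cite{JS}).
The Euler factors are algebraic by \cite{Cl}.
This proves the proposition.
\end{proof}

\subsection{Three interpretations}

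\begin{proposition}\label{prop: three}
Let $\psi$ be admissible for $i$.

In case $({\rm N})$, there is an extension $\E$ of $\Qb(0)$ by $N$ with $\reg(\E)\sim Z(\psi)\,\omega_i'$.

In case $({\rm C}')$, we have $\gamma Z(\psi)\sim Q_i$.

In case $({\rm C}'')$, we have $\gamma'Z(\psi)\sim1$.
\end{proposition}

\begin{proof}
We begin with a remark common to all cases.
Let $\rho\colon\widetilde T\to\bigwedge^{n-1}T_o^*\D_W\otimes V_\lambda$ be an $H_o$-map over $\Qb$ which sends $\xi$ to a nonzero multiple of $\alpha\otimes v_\lambda$.
Since $T$ occurs only once in $\widetilde T$, the pairing $(x,x')\mapsto\rho(x)\wedge\overline{x'}$ on $\widetilde T\times T$ is a multiple of the inner product.
The factor is algebraic, and nonzero because $\alpha\wedge\bar\alpha\neq0$.
Proposition \ref{prop: zeta} and Lemma \ref{lem: delta} therefore give
\begin{equation}\label{eqn: common}
\int_Y\rho(\Eis(\theta))\wedge\bar\omega\;\sim\;Z(\psi)\,\langle\omega_i',\omega_i\rangle .
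\end{equation}
Note also that an $(n-1)$-form of type other than $(h_i,h_i')$ is pointwise orthogonal to $\omega$.

\smallskip
\textit{Case} (N).
The vector $v_{-1-q_i}\in V_\Lambda$ is a highest weight vector of weight $\lambda$ for $H$.
So there is an $H$-projection $V_\Lambda\to V_\lambda$ sending it to $v_\lambda$.
Composing with the orthogonal projection, we obtain a morphism $H^{n-1}(Y,V_\Lambda)\to M$.
Let $M_0\subset M$ be the image of $H^{n-1}(X,V_\Lambda)$.

By (H2) for $X$, the jumps of $F$ on $H^*(X,V_\Lambda)$ are among
\begin{equation*}
h_j+1\ \ (j<i),\qquad a,\qquad n-b,\qquad h_j\ \ (j>i).
\end{equation*}
This list contains $h_i$ only if $q_i=-1$.
Similarly, $h_i'$ is a jump of $\Fb$ only if $p_i=-1$.
Since $p_i+q_i\leq-3$, the type $(h_i,h_i')$ does not occur in $M_0$.
By semisimplicity we can write $M=M_0\oplus M_1$.

Consider the exact sequence of motives, with coefficients in $V_\Lambda$,
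\begin{equation*}
H^{n-1}(X)\to H^{n-1}(Y)\to H^n(X,Y)\to H^n(X)\to H^n(Y).
\end{equation*}
By Proposition \ref{prop: motivic} it gives an extension of $M(\psi)$ by the cokernel of the first map.
We push it out along the map from this cokernel to $M/M_0\simeq M_1\subset M$, and twist by $M(\psi)^\vee$.
This defines $\E$.

To compute the regulator we use (H1).
The restrictions of $\Eis(\theta')$ and $\Eis(\theta'')$ to $Y$ are exact.
By strictness they equal $d\beta'$ and $d\beta''$, with $\beta'\in F^a$ and $\beta''\in\Fb^b$.
The cocycles $(\Eis(\theta'),\beta')$ and $(\Eis(\theta''),\beta'')$ of the mapping cone represent lifts $\varepsilon'$ and $\varepsilon''$.
By \eqref{eqn: transgression}, $\varepsilon'-\varepsilon''$ is the image of the closed form
\begin{equation*}
\beta'-\beta''-\Eis(\eta)|_Y .
\end{equation*}
The regulator is its component along $\omega_i'$, which we find by pairing with $\omega$.
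Since $a>h_i$ and $b>h_i'$, the forms $\beta'$ and $\beta''$ do not contribute.
Among the $\eta_l$, only $\theta$ has type $(h_i,h_i')$.
Now apply \eqref{eqn: common}, with $\rho$ the restriction of forms followed by $V_\Lambda\to V_\lambda$.

\smallskip
\textit{Case} $({\rm C}')$.
Here $a=h_i$.
Let $\B_i^X$ and $\B_i^Y$ be the bundles of (H2) for $(X,V_\Lambda)$ and $(Y,V_\lambda)$.
They are associated with the modules generated by
\begin{equation*}
dz_0\wedge\bigwedge_{j>i}dz_j\otimes v_\nu\qquad\text{and}\qquad\bigwedge_{j>i}dz_j\otimes v_\lambda .
\end{equation*}
Thus $\Eis(\theta')$ is a $\bar\partial$-closed $(0,i-1)$-form with values in $\B_i^X$.
It represents the image of $[\Eis(\theta')]$ in $\Gr_F^aH^n(X,V_\Lambda)=H^{i-1}(\overline X,\B_i^X)$.
By Proposition \ref{prop: motivic} and \eqref{eqn: CM period}, this class becomes rational after multiplication by $\gamma$.

Since $A+1=\lambda_i$, the two generators above are highest weight vectors for $H_o$ of the same weight.
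So there is an $H_o$-map over $\Qb$ sending the first to the second.
On $Y$ the local system $V$ is the sum of $W$ and the unit motive.
Hence this map induces a map $\B_i^X|_{\overline Y}\to\B_i^Y$ defined over $\Qb$.
Let $\rho$ be its tensor product with the restriction of $(0,i-1)$-forms.
Then $\gamma\,\rho(\Eis(\theta'))$ represents a rational class in
\begin{equation*}
H^{i-1}(\overline Y,\B_i^Y)=\Gr_F^{h_i}H^{n-1}(Y,V_\lambda).
\end{equation*}
Its projection to $\Gr_F^{h_i}M$ therefore lies in $\Qb\,\omega_i=\Qb\,Q_i\omega_i'$.
By \eqref{eqn: common}, this projection is $\sim\gamma Z(\psi)\omega_i'$, which is nonzero. Hence $\gamma Z(\psi)\sim Q_i$.

\smallskip
\textit{Case} $({\rm C}'')$.
We apply the complex conjugate argument to $\Eis(\theta'')$, with $\Fb$ and the conjugate de Rham structure.
It shows that $\gamma'Z(\psi)\omega_i'$ lies in $\Qb\,\omega_i'$.
\end{proof}

Case (N) proves the first assertion of Theorem \ref{thm: main}, for all $\lambda$.

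\section{Period relations}\label{sec: proof}

In this section $\lambda$ is regular.
We eliminate $\PP_i$ and $L(N',0)$ from Proposition \ref{prop: three}, and deduce the theorems.

\subsection{Critical values}

We put $\gamma_j=\gamma(h_j,h_j')$, $\gamma_j'=\gamma(h_j',h_j)$ and
\begin{equation*}
\varpi_j=\gamma(p_j,q_j)=\gamma_j/\gamma,\qquad \varpi_j'=\gamma(q_j,p_j)=\gamma_j'/\gamma' .
\end{equation*}
Then $\gamma_j\gamma_j'=\pi^{n-1}$ and $\varpi_j\varpi_j'=\pi^w$.
For $0\leq j\leq n$, we say that $\psi$ has \textit{index $j$} if $w\leq-2$, $\psi$ is not exceptional,
$p_1,\dots,p_j\geq0$ and $q_{j+1},\dots,q_n\geq0$.
In that case we put
\begin{equation*}
R(\psi)=L(N,0)\;\varpi_1'\cdots\varpi_j'\;\varpi_{j+1}\cdots\varpi_n .
\end{equation*}
These definitions also make sense for $n=1$, when $\Pi$ is a Hecke character.

\begin{proposition}\label{prop: relations}
(1) Up to $\Qb^\times$, the number $R(\psi)$ depends only on $\Pi$ and the index $j$.
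Writing $R_j=R_j(\Pi)$ for it, we have $R_0\sim R_n\sim1$.

(2) If $n\geq2$, then $Q_i\sim(R_i/R_{i-1})(\gamma_i/\gamma_i')$ for all $i$.

(3) If $n\geq2$ and $\psi$ is admissible for $i$, then
\begin{equation*}
Z(\psi)\sim(\gamma_i'R_{i-1})^{-1}\,L(N,0)\;\varpi_1'\cdots\varpi_i'\;\varpi_i\cdots\varpi_n .
\end{equation*}
\end{proposition}

\begin{proof}
We use induction on $n$.
For $n=1$, assertion (1) says that a Hecke character of type $(p,q)$ with $p\geq0$ and $p+q\leq-2$ has $L$-value $\sim\Omega^{p-q}\pi^{-p}$ at $0$.
This is Damerell's theorem (\cite{Da}, \cite{Sp}).

Let $n\geq2$ and fix $i$.
The weight $(\mu_j)_{j\neq i}$ is regular, so by Lemma \ref{lem: tau} the induction hypothesis applies to $\Pi'$.
By \eqref{eqn: types N'}, every $\psi$ admissible for $i$ has index $i-1$ with respect to $\Pi'$, and
\begin{equation*}
L(N',0)\prod_{j<i}\varpi_j'\prod_{j>i}\varpi_j\;\sim\;\Omega^{n-1}R_{i-1}(\Pi').
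\end{equation*}
Therefore
\begin{equation}\label{eqn: kappa}
Z(\psi)\sim\kappa_i\,L(N,0)\;\varpi_1'\cdots\varpi_i'\;\varpi_i\cdots\varpi_n,
\qquad \kappa_i=\frac{\PP_i}{\Omega^{n-1}R_{i-1}(\Pi')}.
\end{equation}
The number $\kappa_i$ does not depend on $\psi$.
Now the critical cases of Proposition \ref{prop: three} read
\begin{align}
\kappa_i\,\gamma_i\,R(\psi)&\sim Q_i &&\text{if $\psi$ has index $i$ and $p_i=0$},\label{eqn: edge 1}\\
\kappa_i\,\gamma_i'\,R(\psi)&\sim 1 &&\text{if $\psi$ has index $i-1$ and $q_i=0$}.\label{eqn: edge 2}
\end{align}

To reach the other characters we use Raghuram's theorem (\cite{Ra}, main theorem).
For cohomological cuspidal representations of $\GL_n\times\GL_1$ over $K$,
it says that the ratio of two successive nonzero critical values of the completed $L$-function is algebraic.
Thus $L(N,1)\sim\pi^nL(N,0)$ if both $\psi$ and $\psi|\cdot|^{-1}$ have index $j$.
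This twist lowers all $p_l,q_l$ by $1$ and divides all $\varpi_l,\varpi_l'$ by $\pi$.
So it does not change $R(\psi)$.

Let $\psi$ have index $j$.
Repeating the twist, we may assume that $p_j=0$ or $q_{j+1}=0$.
By \eqref{eqn: edge 1} for $i=j$, the characters with $p_j=0$ all give the same value.
By \eqref{eqn: edge 2} for $i=j+1$, so do those with $q_{j+1}=0$.
For $0<j<n$ these two sets meet.
Indeed, the type with $p_j=q_{j+1}=0$ has $w=h_{j+1}-h_j\leq-2$ by regularity, and every type is realized by a non-exceptional character.
This proves that $R_j$ is well defined.
It also shows that characters as in \eqref{eqn: edge 1} and \eqref{eqn: edge 2} exist for every $i$.
Hence
\begin{equation*}
\kappa_i\gamma_iR_i\sim Q_i,\qquad \kappa_i\gamma_i'R_{i-1}\sim1 .
\end{equation*}
Together with \eqref{eqn: kappa}, this gives (2) and (3).

It remains to determine $R_0$ and $R_n$.
For $i=1$, the form $\omega$ is a section of $\B_1$ defined over $\Qb$.
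The points of $Y$ which occur in $\PP_1$ are algebraic, and the fibers of the Kuga families there are isogenous to powers of $E_0$.
The module $T$ has Hodge type $(h_1,-h_1)$.
So by \eqref{eqn: CM period} the values of $\omega$ at these points lie in $\gamma(h_1,-h_1)T_{\Qb}$.
Since $\Omega$ is real, we get $\PP_1\sim\Omega^{2h_1}\pi^{-h_1}$.
By induction $R_0(\Pi')\sim1$, so $\kappa_1\sim1/\gamma_1'$ and $R_0\sim1$.

Finally, $(\Pi^c,\psi^c)$ has the same $L$-function as $(\Pi,\psi)$, with the roles of $p$ and $q$ exchanged.
Since $\Pi^c$ is the base change of $\bar\sigma$, we obtain $R_n(\Pi)\sim R_0(\Pi^c)\sim1$.
\end{proof}

\subsection{Proof of the theorems}

By Proposition \ref{prop: relations},
\begin{equation*}
Q_1\cdots Q_j\sim R_j\prod_{l\leq j}\gamma_l/\gamma_l' .
\end{equation*}
For $j=n$, Lemma \ref{lem: delta} gives $\delta^2\sim\prod_l\gamma_l^2$. Hence
\begin{equation*}
\delta\sim\gamma_1\cdots\gamma_n .
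\end{equation*}

\begin{proof}[Proof of Theorem \ref{thm: Deligne}]
Let $j$ be the index of $\psi$. By Lemma \ref{lem: c+} (1),
\begin{equation*}
c^+(N)\sim\frac{R_j}{\varpi_1'\cdots\varpi_j'\;\varpi_{j+1}\cdots\varpi_n}\sim L(N,0).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $i$ be the unique index with $p_i,q_i<0$.
Then $\psi$ is admissible for $i$ and is in case (N).
Let $\E$ be the extension of Proposition \ref{prop: three}. By Lemma \ref{lem: c+} (2),
\begin{equation*}
c^+(\E)\sim\frac{Z(\psi)\,\gamma_i'\,R_{i-1}}{\varpi_1'\cdots\varpi_i'\;\varpi_i\cdots\varpi_n}.
\end{equation*}
By Proposition \ref{prop: relations} (3), the right hand side is $\sim L(N,0)$.
\end{proof}

\section{Examples}\label{sec: example}

Let $f$ be a newform of weight $k\geq2$, with trivial character and without complex multiplication.
By \cite{NT}, the base change $\Pi$ of $\Sym^rf$ to $K$ is a cuspidal representation of $\GL_{r+1}$.
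Assume that $r\geq1$ and $r\not\equiv3\bmod4$.
Then $\Pi$ satisfies our hypotheses, and $\lambda$ is regular when $k\geq4$.

Let $g$ be a newform of weight $l\geq2$ with complex multiplication by $K$.
For an integer $m$, the value $L(\Sym^rf\times g,m)$ has the form $L(N,0)$, with $w=r(k-1)+l-1-2m$.
Here $N$ is built from the motive $M$ on the ball quotient; we do not identify $M$ with a twist of a symmetric power of the motive of $f$.
The integer $r(N)$ counts the numbers $0,\,k-1,\,\dots,\,r(k-1)$ in the open interval
\begin{equation*}
\big(\,r(k-1)+l-1-m,\ \ m\,\big).
\end{equation*}

\subsection{Regular weights}

Take $f=\Delta$ and $r=4$, and let $g$ correspond to a CM elliptic curve $A$ over $\Q$.
The $L$-function $L(\Sym^4\Delta\times A,s)$ has degree $10$, and its only critical point is $m=23$.
For $24\leq m\leq33$ the interval contains only the number $22$.
So each of these ten non-critical values is, up to $\Qb^\times$, the period of a critical motive of rank $6$.
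This motive is constructed from a pair of ball quotients of dimensions $5$ and $4$.

\subsection{Edge components}

Let $k=2$, so that $\lambda=0$.
For $l\geq r+2$ and $m=l$, we have $w\leq-3$, and the interval contains only the number $r$.
After conjugation we may take $i=1$.
Then $\Eis(\theta')$ is holomorphic, and its class lies in the last step of the Hodge filtration of $H^n(X,V_\Lambda)$.
This is the analogue with coefficients of the edge components of \cite{Ma}.
Theorem \ref{thm: main} shows that such a class is glued nontrivially to the cohomology of $Y$ with constant coefficients.
Its regulator is given by Propositions \ref{prop: zeta} and \ref{prop: three}.
We do not obtain the identity $L(N,0)\sim c^+(\E)$ here, because the argument of \S\ref{sec: proof} would require nonvanishing central values.

\appendix

\section{The archimedean integral}\label{sec: appendix}

We keep the notation of \S\ref{sec: restriction}.
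By Lemma \ref{lem: forms} (2), the function $\Phi_s\colon G(\R)\to\Hom(T,\widetilde T)$ is given by
\begin{equation*}
\Phi_s(\mathsf n\,m(t)\,k)=t^{-a}\,\bar t^{-b}\,(t\bar t)^{-s}\,k^{-1}|_T,\qquad \mathsf n\in P_u(\R),\ k\in G_o .
\end{equation*}
Let $\mathcal F$ be the space of smooth functions $F\colon H(\R)\to T$ of moderate growth, with $F(hk)=k^{-1}F(h)$ for $k\in H_o$,
which have the infinitesimal character of $V_\lambda^\vee$.
It contains $h\mapsto\omega(h_fh)$ for every $h_f$.
We prove the following proposition, which was used in the proof of Proposition \ref{prop: zeta}.

\begin{proposition}\label{prop: arch}
For $F\in\mathcal F$, $v\in T$ and ${\rm Re}(s)\gg0$, we have
\begin{equation*}
\int_{H(\R)}\langle\Phi_s(h)v,F(h)\rangle\,dh=I_\infty(s)\,\langle v,F(1)\rangle,
\end{equation*}
where, for a constant $C\in\Qb^\times$,
\begin{equation*}
I_\infty(s)=C\,\pi^{n-1}\prod_{j<i}\frac1{s-q_j}\prod_{j>i}\frac1{s-p_j}.
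\end{equation*}
\end{proposition}

The numbers $q_j$ $(j<i)$ and $p_j$ $(j>i)$ are negative integers, so $I_\infty(0)\sim\pi^{n-1}$.
As in the proof of the multiplicativity of doubling integrals \cite{LR}, we evaluate the integral on a principal series.

\subsection{Reduction to one function}

Write $h=\left(\begin{smallmatrix}h_{11}&h_{12}\\ h_{21}&d\end{smallmatrix}\right)$ with respect to $U_\C\oplus\C e_-$.
Comparing the images of $\ell$, we find that $h=k\,m(\bar d)^{-1}\mathsf n$, where $\mathsf n\in P_u(\R)$ and $k\in G_o$ fixes $e_-$.
The $U$-block of $k$ is $h_{11}-h_{12}d^{-1}h_{21}$, and $\det k=\det h\cdot\bar d/d$.
Let $\Psi(h)\in{\rm End}(T)$ be the orthogonal projection of $\Phi_s(h^{-1})$. Then
\begin{equation}\label{eqn: Psi}
\Psi(h)=\bar d^{-a}\,d^{-b}\,|d|^{-2s}\;{\rm pr}_T\circ k|_T .
\end{equation}

We have $\Psi(k_1hk_2)=k_1\Psi(h)k_2$ for $k_1,k_2\in H_o$.
This is clear for $k_1$, and for $k_2\in S(\R)$.
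If $k_2$ multiplies $e_-$ by $t$, it is the product of $m(t)$ and an element of $\U(\C e_+)$, which commutes with $H$.
The claim then follows from $a-b-\mu_i=\lambda_i+n+1-2i$.

\begin{lemma}\label{lem: mean value}
There is a scalar $I_\infty(s)$ for which the first identity of Proposition \ref{prop: arch} holds for all $F$ and $v$.
\end{lemma}

\begin{proof}
Put $\Theta(h)=\int_{H_o}\langle\,\cdot\,,k^{-1}v\rangle F(kh)\,dk\in{\rm End}(T)$, with $H_o$ of volume $1$.
By the equivariance of $\Psi$, our integral equals $\int{\rm tr}(\Psi(h^{-1})\Theta(h)^*)\,dh$.
The function $\Theta$ is determined by its trace, which is real analytic and invariant under conjugation by $H_o$.
So it is determined by the derivatives of the trace at $1$ along the $H_o$-invariants in the enveloping algebra of $\mathfrak{gl}_n$.
These invariants are generated by the centers for $\mathfrak{gl}_n$ and $\mathfrak{gl}_{n-1}\times\mathfrak{gl}_1$, which act by given scalars.
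Hence $\Theta$ is a fixed function multiplied by ${\rm tr}\,\Theta(1)=\langle F(1),v\rangle$.
\end{proof}

\subsection{Evaluation}

Complex conjugation exchanges $i$ with $n+1-i$, and $p$ with $q$. So we may assume that $i<n$.

For a set $J$ of indices different from $i$, let $D_J$ be the principal minor of $h$ on $\{e_j\}_{j\in J}\cup\{e_-\}$.
The principal minor of $k$ on $J$ is $D_J/d$.
The matrix coefficient of a highest weight vector is a product of leading principal minors.
For a unitary matrix, each principal minor is the determinant times the conjugate of the complementary minor.
Scaling the inner product so that $\xi$ has length $1$, we obtain from \eqref{eqn: Psi}
\begin{multline}\label{eqn: coefficient}
\langle\Psi(h)\xi,\xi\rangle=(\det h)^{\mu_i}\,|d|^{-2s}\,d^{-b-\mu_1}\,\bar d^{-a+\mu_n}\\
\times\prod_{l<i}D_{\{1,\dots,l\}}^{\,\mu_l-\mu_{l+1}}\;\prod_{l>i}\overline{D}_{\{l,\dots,n\}}^{\,\mu_{l-1}-\mu_l}.
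\end{multline}

We now apply the construction of \S\ref{ssec: forms} to $(W,\lambda)$ in place of $(V,\Lambda)$, with $e_{i+1}$ in place of $e_+$.
From here on $\ell$, $\ell'$, $m(t)$ refer to $W$.
Let $F$ be the function attached to the resulting form $\theta'$, scaled so that $F(1)=\xi$.
By Lemma \ref{lem: forms} (2),
\begin{equation*}
F(\mathsf n\,m(t))=t^{-h_i-h_{i+1}'}\,\xi=t^{-(n-1+p_i-p_{i+1})}\,\xi\qquad(t>0).
\end{equation*}
The components of $F$ lie in the principal series induced from the character $t^{-h_i}\bar t^{-h_{i+1}'}$
and the dual of the representation of highest weight $(\mu_j)_{j\neq i,i+1}$.
This has the infinitesimal character of $V_\lambda^\vee$, so $F\in\mathcal F$.
By Lemma \ref{lem: mean value},
\begin{equation*}
I_\infty(s)=\int_{H(\R)}\langle\Psi(h)\xi,F(h^{-1})\rangle\,dh .
\end{equation*}

The integrand is left $H_o$-invariant, so we may take $h=m(t)^{-1}\mathsf n$ with $t>0$.
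Here $\mathsf n$ is given by $z=(z_j)_{j\neq i,i+1}\in\C^{n-2}$ and $x\in\R$ as
\begin{equation*}
\ell\mapsto\ell,\qquad e_j\mapsto e_j-\bar z_j\ell,\qquad \ell'\mapsto\ell'+z-\tfrac12\big(|z|^2+\sqrt{-1}\,x\big)\ell .
\end{equation*}
Up to $\Qb^\times$, the measure is $t^{2n-2}\,\frac{dt}{t}\,dx\,dz$.
Put $u_j=|z_j|^2$ and $\Xi=1+t^{-2}+\sqrt{-1}\,x$. Then $\det h=1$, and
\begin{equation*}
D_J=\frac t2\Big(\Xi+\sum_{j}u_j-2\sum_{j\in J}u_j\Big)\quad(i+1\notin J),\qquad D_J=1\quad(i+1\in J).
\end{equation*}
The case $J=\emptyset$ gives $d$.
The integration over the arguments of the $z_j$ contributes $\pi^{n-2}$.

In \eqref{eqn: coefficient} the exponents of the $D_J$ with $J\neq\emptyset$ are nonnegative integers.
So we may shift the contour in $x$, adding $\sum_{j<i}u_j-\sum_{j>i+1}u_j$ to $\sqrt{-1}\,x$.
The real parts of $d$ and $\bar d$ stay positive during the shift.
Afterwards $D_{\{1,\dots,l\}}$ for $0\leq l<i$, and $\overline D_{\{l,\dots,n\}}$ for $i+1<l\leq n+1$, become
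\begin{equation*}
\frac t2\Big(\Xi+2\sum_{l<j<i}u_j\Big)\qquad\text{and}\qquad\frac t2\Big(\overline\Xi+2\sum_{i+1<j<l}u_j\Big).
\end{equation*}

We integrate over $u_1,u_2,\dots,u_{i-1}$ in this order.
At each stage the variable occurs in a single power, and $u_j$ contributes
\begin{equation*}
\frac1{2(s+b+\mu_j-j)}=\frac1{2(s-q_j)} .
\end{equation*}
Next we integrate over $u_n,u_{n-1},\dots,u_{i+2}$. Here $u_j$ contributes
\begin{equation*}
\frac1{2(s+a-\mu_j-(n+1-j))}=\frac1{2(s-p_j)} .
\end{equation*}
What remains of \eqref{eqn: coefficient} is $(t/2)^{-\beta_1-\beta_2-n+2}\,\Xi^{-\beta_1}\overline\Xi^{-\beta_2}$, where
\begin{align*}
\beta_1&=s+b+\mu_i-(i-1)=s-p_i,\\
\beta_2&=s+a-\mu_{i+1}-(n-i-1)=s-p_{i+1}+1 .
\end{align*}

Put $y=t^{-2}$. Cauchy's formula gives
\begin{equation*}
\int_{\R}\Xi^{-\beta_1}\overline\Xi^{-\beta_2}\,dx
=2\pi\,\big(2(1+y)\big)^{1-\beta_1-\beta_2}\,\frac{\Gamma(\beta_1+\beta_2-1)}{\Gamma(\beta_1)\Gamma(\beta_2)} .
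\end{equation*}
The powers of $2$ which depend on $s$ cancel.
The powers of $t$, including those from $F$ and from the measure, combine to $y^{\beta_2-1}$.
Finally,
\begin{equation*}
\int_0^\infty y^{\beta_2-1}(1+y)^{1-\beta_1-\beta_2}\,\frac{dy}y=\frac{\Gamma(\beta_2-1)\,\Gamma(\beta_1)}{\Gamma(\beta_1+\beta_2-1)} .
\end{equation*}
So the last two integrations contribute a nonzero rational multiple of $\pi/(\beta_2-1)=\pi/(s-p_{i+1})$.
This completes the proof of Proposition \ref{prop: arch}. \qed

\end{document}
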